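\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\Rm}{\mathbb R}
\newcommand{\Cm}{\mathbb C}
\newcommand{\Zm}{\mathbb Z}
\newcommand{\Nm}{\mathbb N}
\newcommand{\Tm}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mH}{\mathcal H}
\newcommand{\mL}{\mathcal L}
\newcommand{\mT}{\mathcal T}
\newcommand{\mX}{\mathcal X}
\newcommand{\mB}{\mathcal B}
\newcommand{\mO}{\mathcal O}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sC}{\mathsf C}
\newcommand{\sP}{\mathsf P}
\newcommand{\trr}{\operatorname{tr}}
\newcommand{\Fin}{F^{\rm in}}
\newcommand{\Fout}{F^{\rm out}}
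\newcommand{\eps}{\varepsilon}

\title{Quantum diffusion of topologically protected surface transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A stack of two-dimensional topological insulators carries a sheet of protected edge states on its side. We prove that, in a static random potential of fixed small strength $\lambda$, these states travel ballistically along the edge and diffuse across the layers for all times. As $t\to\infty$, the disorder-averaged law of the layer index divided by $\sqrt t$ converges, with all its moments, to a mixture of Gaussians, one for each energy. The diffusion constant agrees with that of the Boltzmann equation up to a relative error $O(\lambda)$. The transmission matrix of a long disordered slab obeys the same central limit theorem. The proof reduces the Hamiltonian exactly to a unitary cocycle with exponentially decaying memory, and establishes a spectral gap for the averaged cocycle. The results apply to stacks of Dirac operators with domain walls and to stacks of lattice Chern insulators with Anderson disorder.
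\end{abstract}

\noindent{\bf AMS:} 82B44, 82C70, 81U20, 81Q10, 60F05.

\section{Introduction}

The interface between two planar insulators in different topological phases supports waves, and more of them run in one direction than in the other; see \cite{PS} for a general account. The imbalance is measured by the edge conductivity $\sigma_I={\rm Tr}\, i[H,P]\varphi'(H)$ of \cite{SKR}, where $P$ switches from $0$ to $1$ along the interface and $\varphi$ does so across a bulk gap. Chen and Bal \cite{CB} built a scattering theory for $H=H_0+Q$, with $Q$ decaying along the interface, and showed that
\begin{equation}\label{eq:CB}
 2\pi\sigma_I=\trr T_+^*T_+-\trr T_-^*T_-=n_+-n_- .
\end{equation}
Here $T_\pm$ are the transmission matrices and $n_\pm$ the numbers of modes of $H_0$ in the two directions.

Formula \eqref{eq:CB} says how much current crosses a perturbation. It does not say what the wave looks like after a long stretch of disorder. This matters most when there are infinitely many protected channels, as on the side of a three-dimensional stack of coupled layers. That side is a two-dimensional disordered system, where one would normally expect localization. Chalker and Dohmen \cite{CD} and Balents and Fisher \cite{BF} predicted instead a \emph{chiral metal}, ballistic along the edge and diffusive across the layers. Such surface conduction was observed in \cite{Druist}.

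\medskip

The aim of this paper is to prove the prediction. We take $H=H_0+\lambda Q$. The operator $H_0$ is periodic along the surface, and its modes in an energy interval $I$ all move the same way along the edge. The potential $Q$ is bounded, i.i.d.\ and independent of time, and it may fill the bulk as well as the surface. Let $Z$ be the layer index. For every \emph{fixed} $\lambda\in(0,\lambda_0)$ and localized wave packets $\psi(t)=e^{-itH}f(H)\phi$ with energies in $I$, we show that
\begin{equation}\label{eq:msd}
 \lim_{t\to\infty}\frac1t\,\E\|Z\psi(t)\|^2=\int D(E)\,|f(E)|^2\,d\mu_\phi(E),\qquad 0<D(E)<\infty,
\end{equation}
where $\mu_\phi$ is the averaged spectral measure of $\phi$. We also prove the corresponding central limit theorem and identify $D(E)$ to leading order in $\lambda$; see Theorem \ref{thm:main}.

For edge states, the known results that hold at fixed disorder mostly concern the spectral type. The spectrum is purely absolutely continuous at weak disorder \cite{FGW}, and it has an absolutely continuous part whenever the index is nonzero \cite{BW,DSZ,BY}. The mixing of finitely many edge modes is described in \cite{Bal}, in a scaling limit of vanishing disorder.

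Deriving diffusion from a static random potential is a long-standing problem. The Boltzmann equation is known at times of order $\lambda^{-2}$ \cite{EY}, and diffusion up to times $\lambda^{-2-\eps}$ \cite{ESY1,ESY2,BDH}. For random band matrices it is known in boxes whose size is polynomial in the band width \cite{DYYY}. Two recent preprints address the spectral type of the Anderson model with uniform site potentials. They announce absolutely continuous spectrum at weak disorder in dimension at least three \cite{OA3}, and pure point spectrum at every disorder in dimension two \cite{OA2}. The latter rules out our central limit theorem for that model on $\Zm^2$.

Diffusion for all times has been proved when the potential fluctuates in time as a Markov process \cite{Pi,KS}, or when the particle is coupled to a thermal bath \cite{DRF}. Results of this kind are the closest to ours. Indeed, in the idealized model $-i\partial_x+\Delta_z+Q(x,z)$ of the physics literature, the coordinate $x$ is exactly a time variable. This is not so for the Hamiltonians treated here, whose dispersion need not be linear and whose evanescent modes carry information backwards. To our knowledge, apart from such idealized models, \eqref{eq:msd} is the first proof of diffusion for all times under a time-independent Hamiltonian with short-range hopping and an i.i.d.\ potential of fixed strength.

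\medskip

The proof has two main steps. We first show that, at each energy, $H$ is exactly equivalent to a unitary evolution in $x$ whose steps depend on the disorder both ahead and behind, with exponentially decaying weights. The construction adapts the ``special solutions'' of equations with small delay \cite{Dr}, and unitarity comes from a conserved current, as in \cite{CB}. We then average this evolution on a weighted Hilbert space in which the shift of the disorder is a strict contraction. That space is modeled on the anisotropic spaces of hyperbolic dynamics \cite{BKL}. The passage from a spectral gap to a central limit theorem is the Nagaev--Guivarc'h method \cite{HH}, used for quantum dynamics in \cite{KS,DRF}.

The results have three limitations: the disorder is weak, counter-propagating modes are excluded, and the statements concern averages over the disorder.

\medskip

Section \ref{sec:main} states the hypotheses and the results. Section \ref{sec:lap} contains the reduction to a unitary cocycle and the resulting limiting absorption principle. The spectral gap is proved in section \ref{sec:gap} and the limit theorems in section \ref{sec:asym}. Section \ref{sec:Dirac} checks the hypotheses for Dirac and lattice operators.

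\section{Main assumptions and main results}\label{sec:main}

Let $\fh$ be a separable Hilbert space and $\mH=\ell^2(\Zm^2;\fh)$. A point $(x,z)\in\Zm^2$ labels a cell of the surface, with $x$ running along the edge and $z$ numbering the layers. All other variables, including the distance $y$ to the surface, are carried by $\fh$. We write $X$ and $Z$ for multiplication by $x$ and $z$, and $\psi_x\in\ell^2(\Zm;\fh)$ for the slice of $\psi$ at $x$. Inner products $(\cdot,\cdot)$ are linear in the second argument. The Fourier transform is $\hat\psi(\xi,p)=\sum e^{-i(\xi x+pz)}\psi(x,z)$, with $\xi,p\in\Tm=\Rm/2\pi\Zm$. We fix a compact interval $I$ with nonempty interior $\mathring I$.

\begin{hypothesis}[{[H1]}]
(o) $H_0$ is self-adjoint on $\mH$ and commutes with translations. Its fibers $\hat H_0(\xi,p)$ are self-adjoint on $\fh$, and $(\hat H_0(\xi,p)-i)^{-1}$ is real analytic on $\Tm^2$ in operator norm.
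\\[1mm]
(i) There are an open interval $I'\supset I$ and continuous functions $\kappa_1,\dots,\kappa_\nu:I'\times\Tm\to\Rm$, $\nu\ge1$, everywhere distinct modulo $2\pi$, with the following property. An energy $E\in I'$ belongs to the spectrum of $\hat H_0(\xi,p)$ if and only if $\xi=\kappa_n(E,p)$ modulo $2\pi$ for some $n$. It is then an isolated simple eigenvalue, and its branch $\mathcal E(\xi,p)$ satisfies $\partial_\xi\mathcal E>0$.
\\[1mm]
(ii) For each $E\in I$, at least one of the functions $\kappa_n(E,\cdot)$ is not constant.
\end{hypothesis}

In the notation of \eqref{eq:CB}, condition (i) says that $n_+=\nu$ and $n_-=0$ at each $p$. It cannot hold when $\fh$ is finite dimensional, since the bands are then periodic in $\xi$. This is where the topological bulk is needed. Condition (ii) says that the layers are coupled.

By the implicit function theorem, $\kappa_n$ is real analytic and $\partial_E\kappa_n>0$. Let $\phi_n(E,p)\in\fh$ be a unit eigenvector at $\xi=\kappa_n(E,p)$. Complex line bundles over $I\times\Tm$ are trivial. We may thus take $\phi_n$ real analytic and periodic in $p$, by approximating a continuous section with a polynomial in $E$ and $e^{\pm ip}$, then projecting and normalizing. Define
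\[
 \Gamma_n=(\partial_E\kappa_n)^{1/2}\phi_n,\qquad \Gamma=(\Gamma_1,\dots,\Gamma_\nu):\Cm^\nu\to\fh,\qquad U_0={\rm diag}(e^{i\kappa_n}).
\]
The $\Gamma_n$ are the modes normalized to unit current. We also regard $\Gamma$ and $U_0$ as Fourier multipliers in $z$, acting on the channel space $\ell^2(\Zm;\Cm^\nu)$.

\begin{hypothesis}[{[H2]}]
$(Q\psi)(x,z)=Q_{x,z}\psi(x,z)$, where the $Q_{x,z}$ are independent copies of a strongly measurable random self-adjoint operator $q$ on $\fh$, with $\|q\|\le1$ and $\E q=0$.
\end{hypothesis}

No regularity of the law of $q$ is required. Set $\hat a(p,p')=\Gamma(E,p)^*\,q\,\Gamma(E,p')$, a random $\nu\times\nu$ matrix.

\begin{hypothesis}[{[H3]}]
For all $E\in I$ and $p\in\Tm$, the matrix $\hat a(p,p)$ is not almost surely zero, and no subspace of $\Cm^\nu$ other than $\{0\}$ and $\Cm^\nu$ is almost surely invariant under it.
\end{hypothesis}

For $\nu=1$ this only asks that the disorder be felt by the mode. Give $\{1,\dots,\nu\}\times\Tm$ the uniform probability measure, and let $\langle\cdot\rangle$ be the corresponding mean. On the associated $L^2$ space, Fermi's golden rule gives the collision operator
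\begin{equation}\label{eq:B}
 (\mB b)_n(p)=\sum_{n'}\int_\Tm \E|\hat a_{nn'}(p,p')|^2\,\big(b_n(p)-b_{n'}(p')\big)\frac{dp'}{2\pi}.
\end{equation}
By Lemma \ref{lem:coercive} below, $\mB$ is positive and invertible on functions of mean zero, such as $\partial_p\kappa$.

\paragraph{Quantum diffusion.} Let $H=H_0+\lambda Q$. For $\phi\in\mH$ put $\mu_\phi(A)=\E(\phi,1_A(H)\phi)$.

\begin{theorem}\label{thm:main}
Assume [H1]--[H3]. There is $\lambda_0>0$ such that, for each $\lambda\in(0,\lambda_0)$, there are positive continuous functions $v$ and $D$ on $I$ with the following properties.

\noindent(i) Let $\phi\in\mH$, let $f$ be a bounded Borel function vanishing outside $I$, and set $\psi(t)=e^{-itH}f(H)\phi$. For all $\xi,k\in\Rm$,
\begin{equation}\label{eq:clt}
 \lim_{t\to+\infty}\E\big(\psi(t),e^{i\xi X/t+ikZ/\sqrt t}\,\psi(t)\big)=\int e^{i\xi v(E)-\frac12D(E)k^2}\,|f(E)|^2\,d\mu_\phi(E).
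\end{equation}
(ii) If $\phi$ is supported in finitely many cells and $f\in C_c^\infty(\mathring I)$, then all the joint moments of $X/t$ and $Z/\sqrt t$ converge to those of the limit law. In particular \eqref{eq:msd} holds.

\noindent(iii) Uniformly on $I$, as $\lambda\to0$,
\begin{equation}\label{eq:vD}
 \frac1{v}=\langle\partial_E\kappa\rangle+O(\lambda),\qquad
 \frac{D}{v}=\frac2{\lambda^2}\,\big\langle\partial_p\kappa\;\mB^{-1}\partial_p\kappa\big\rangle+O(\lambda^{-1}).
\end{equation}
\end{theorem}

Thus the part of the wave at energy $E$ is found near $x=v(E)t$, spread over the layers as a centered Gaussian of variance $D(E)t$. For $\lambda=0$ the spreading in $z$ is ballistic.

\paragraph{Transmission matrix of a long slab.} Now keep the disorder only in the slices $0\le x<L$, and let $R_L(E)$ be the resolvent of the resulting operator. Its blocks $R_L(E)(x,x')$ act on $\ell^2(\Zm;\fh)$. Following Fisher and Lee \cite{FL}, we read the transmission matrix off these blocks.

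\begin{theorem}\label{thm:slab}
Assume [H1]--[H3], and let $0<\lambda<\lambda_0$ and $E\in I$. There is a unique bounded operator $T_L$ on $\ell^2(\Zm;\Cm^\nu)$ such that, in operator norm,
\begin{equation}\label{eq:FL}
 R_L(E+i0)(x,x')=i\,\Gamma U_0^{x-L}\,T_L\,U_0^{-x'}\Gamma^*+o(1),\qquad x\to+\infty,\quad x'\to-\infty .
\end{equation}
It is unitary, and its $\nu\times\nu$ blocks $T_L(z,z')$ satisfy
\[
 \lim_{L\to\infty}\ \frac1\nu\sum_{z\in\Zm}e^{ikz/\sqrt L}\ \E\,\trr\, T_L(z,0)^*T_L(z,0)=\exp\Big(-\frac{D(E)}{2v(E)}k^2\Big),\qquad k\in\Rm.
\]
\end{theorem}

Unitarity is the form that \eqref{eq:CB} takes here. The limit describes how the protected current is shared among the layers. Theorems \ref{thm:main} and \ref{thm:slab} are proved in section \ref{sec:asym}.

\paragraph{Application to Dirac and lattice operators.} Let $h$ be the edge Hamiltonian of one layer. We couple neighboring layers with a hopping amplitude $t_\perp>0$:
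\begin{equation}\label{eq:stack}
 (H_0\psi)(z)=h\psi(z)+t_\perp\big(\psi(z+1)+\psi(z-1)\big).
\end{equation}
The first example is the Dirac operator of \cite{CB}, reflected so that its edge mode moves to the right:
\begin{equation}\label{eq:Dirac}
 h=i\sigma_1\partial_s-i\sigma_2\partial_y+m(y)\sigma_3\quad\text{on }L^2(\Rm^2;\Cm^2),\qquad m(y)-y\ \text{bounded}.
\end{equation}
The cells are the strips $x\le s<x+1$. At wave number $\xi$ in $s$, the spectrum of $h$ consists of a simple eigenvalue $\xi$, with a unit eigenvector $\phi_0(y)$ independent of $\xi$, and of the values $\pm(\xi^2+\rho_n)^{1/2}$ with $0<\rho_1<\rho_2<\cdots$ \cite[Section 6.1]{CB}. For $m(y)=y$ one has $\rho_n=2n$.

\begin{theorem}\label{thm:examples}
Let $\varpi$ be a real random variable with $|\varpi|\le1$, $\E\varpi=0$ and $\E\varpi^2>0$. Hypotheses [H1]--[H3] hold for \eqref{eq:stack}, with $\nu=1$, in the following two cases.

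\noindent(i) $h$ is given by \eqref{eq:Dirac}, and $|E|<\sqrt{\rho_1}-2t_\perp$ on $I$. The disorder is $q=\varpi\,u(s,y)$, where $u$ is a Hermitian matrix function on the cell with $\|u\|_\infty\le1$ and $\iint\phi_0^*u\phi_0\,ds\,dy\ne0$.

\noindent(ii) $h$ is a bounded finite-range operator on $\ell^2(\Zm\times\Nm;\Cm^N)$, invariant under translation in $x$. Each energy of an interval $(E_1,E_2)$ lies in the spectrum of exactly one fiber $\hat h(\xi)$, as an isolated simple eigenvalue with positive velocity, and $I\subset(E_1+2t_\perp,E_2-2t_\perp)$. The operator $Q$ is the Anderson potential given by independent copies of $\varpi$ at all sites of the half-space $\Zm\times\Nm\times\Zm$.
\end{theorem}

\section{Limiting absorption principle and current conservation}\label{sec:lap}

This section is deterministic and uses only [H1] and the bound $\|Q_{x,z}\|\le1$. For an analytic family we write $A^\dagger(E,\lambda)=A(\bar E,\bar\lambda)^*$. The shift in $x$ is $(Sc)_x=c_{x+1}$, and $R_0(E)$ and $R(E)$ are the resolvents of $H_0$ and $H$.

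\subsection{The unperturbed resolvent}

\begin{lemma}\label{lem:free}
There are $\gamma_0>0$ and a complex neighborhood $\mO=\overline{\mO}^{\,*}$ of $I$, symmetric about the real axis, such that $\kappa_n$, $\Gamma_n$ and
\[
 \hat K=(\hat H_0(\xi,p)-E)^{-1}-\sum_n\frac{i\,\Gamma_n\Gamma_n^\dagger}{e^{i(\xi-\kappa_n)}-1}
\]
extend to bounded analytic functions of $E\in\mO$, $|\operatorname{Im}\xi|\le\gamma_0$, $|\operatorname{Im}p|\le\gamma_0$. The operator $K$ with fibers $\hat K$ satisfies
\begin{equation}\label{eq:free}
 R_0(E)=K+i\Gamma(S-U_0)^{-1}U_0\Gamma^\dagger\quad(E\in\mO\setminus\Rm),\qquad K-K^*=i\Gamma\Gamma^*\quad(E\in\mO\cap\Rm).
\end{equation}
\end{lemma}

\begin{proof}
Consider a real point with $\xi=\kappa_n(E,p)$. Near it, analytic perturbation theory \cite{Kato} writes the resolvent as $(\mathcal E-E)^{-1}$ times the eigenprojection, plus an analytic term. Moreover $\mathcal E-E$ is the product of $\xi-\kappa_n$ and a nonvanishing analytic function. The resolvent therefore has a simple pole at $\xi=\kappa_n$, with residue $\Gamma_n\Gamma_n^\dagger$. The $n$th subtracted term has the same pole and residue. Near all other real points every term is analytic, and compactness gives $\gamma_0$ and $\mO$.

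Since $\partial_E\kappa_n>0$, we may shrink $\mO$ so that $|e^{i\kappa_n}|\ne1$ for real $p$ and nonreal $E$. The first identity in \eqref{eq:free} is then the definition of $K$. The second follows from $i(e^{i\theta}-1)^{-1}=\frac12\cot\frac\theta2-\frac i2$.
\end{proof}

\subsection{Operators with exponentially decaying memory}

Let $\Omega$ be the set of all arrays $\omega=(Q_{x,z})$ of self-adjoint contractions on $\fh$. Write $\omega_x=(Q_{x,z})_{z\in\Zm}$ and $(\sigma\omega)_x=\omega_{x+1}$. A \emph{slice operator} is a strongly measurable family $A(\omega)$ of bounded operators between spaces $\ell^2(\Zm;\mathfrak g)$, with $\mathfrak g=\Cm$, $\Cm^\nu$ or $\fh$, that is covariant under translations in $z$. It has \emph{radius} $m$ if it depends only on $\omega_{-m},\dots,\omega_m$. For a small $\gamma>0$ set
\[
 A^{(k)}=e^{ikZ}Ae^{-ikZ},\qquad |A|=\sup_{\omega\in\Omega}\ \sup_{|\operatorname{Im}k|\le\gamma}\|A^{(k)}(\omega)\|,\qquad \Theta A=A\circ\sigma.
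\]
A slice operator acts on sequences by $(Ac)_x=A(\sigma^x\omega)c_x$, so that $\Theta A=SAS^{-1}$.

For $\beta>0$, let $\fA_\beta$ be the space of sums
\[
 A=\sum_{m\ge0}\sum_{|j|\le m}A_{m,j}S^j,\qquad \|A\|_\beta=\inf\sum_{m,j}e^{\beta m}|A_{m,j}|<\infty,
\]
where $A_{m,j}$ is a slice operator of radius $m$ and the infimum is over all such representations. This space is complete, being a quotient of an $\ell^1$ sum. The product of two terms of radii $m$ and $m'$ is a term of radius $m+m'$, so the norm is submultiplicative. Also $\|S^{\pm1}\|_\beta\le e^\beta$. Writing $A=\sum_jA_jS^j$ with slice operators $A_j$, we have
\begin{equation}\label{eq:coeff}
 \sum_je^{9\beta|j|}\|A_j\|_\beta\le\|A\|_{10\beta}.
\end{equation}

An invertible slice operator $M$ generates the cocycle
\[
 M^{[j]}=S^j(S^{-1}M)^j,\qquad M_{x,x'}=M^{[x-x']}(\sigma^{x'}\omega).
\]
Each $M^{[j]}$ is a slice operator, equal to $(\Theta^{j-1}M)\cdots(\Theta M)M$ for $j>0$. The solutions of $Sc=Mc$ are the sequences $c_x=M_{x,x'}c_{x'}$. By submultiplicativity,
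\begin{equation}\label{eq:growth}
 \|M^{\pm1}\|_\beta\le e^\beta\quad\Longrightarrow\quad\|(M^{[j]})^{\pm1}\|_\beta\le e^{3\beta|j|}.
\end{equation}

Fix $\alpha=\gamma_0/200$. Then take $\gamma\le\gamma_0/2$ and $\mO$ so small that $|U_0^{\pm1}|\le e^{\alpha/2}$ on $\mO$. By Lemma \ref{lem:free}, $K$ is bounded and analytic on $\mO$ with values in $\fA_{100\alpha}$. The operators $Q$ and
\[
 a=\Gamma^\dagger Q\,\Gamma
\]
are slice operators of radius $0$.

\subsection{Reduction to a unitary cocycle}

\begin{proposition}\label{prop:reduction}
For $E\in\mO$ and small $|\lambda|$, there are a slice operator $U$ and operators $F,\Fin,\Fout$, all bounded and analytic in $(E,\lambda)$ with values in $\fA_{10\alpha}$. For real $\lambda$ they have the following properties.

\noindent(a) $U=U_0(1-i\lambda a)+O(\lambda^2)$ and $\|U^{\pm1}\|_{10\alpha}\le e^\alpha$.

\noindent(b) $U(E)$ is unitary for real $E$. There are positive constants $c_1,c_2,\eta_0$ such that, for $E\in I$ and $0<\eta\le\eta_0$, we have $2c_1\le-iU^*\partial_EU\le c_2/2$ and
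\begin{equation}\label{eq:contract}
 \|U(E+i\eta)\|\le e^{-c_1\eta},\qquad\|U(E-i\eta)^{-1}\|\le e^{-c_1\eta},\qquad\|U(E-i\eta)\|\le e^{c_2\eta}.
\end{equation}
(c) At these energies $E\pm i\eta$,
\begin{equation}\label{eq:resolvent}
 R=F+\Fout(S-U)^{-1}\Fin .
\end{equation}
(d) If $\omega_x=0$ for $x\notin[0,L)$, then $U(\sigma^x\omega)=U_0$ for those $x$. If $\omega=0$, then $\Fout=\Gamma$ and $\Fin=iU_0\Gamma^\dagger$.
\end{proposition}

\begin{proof}
\emph{Step 1: elimination of the evanescent modes.} For small $\lambda$, the Neumann series for $G=(1+\lambda KQ)^{-1}$ converges in $\fA_{100\alpha}$. Put
\[
 W=\lambda QG,\qquad \sC=1-i\Gamma^\dagger W\Gamma=1-i\lambda a+O(\lambda^2).
\]
For nonreal $E$ let $\psi=R\phi$, $u=\phi-\lambda Q\psi$ and $c=i(S-U_0)^{-1}U_0\Gamma^\dagger u$. By \eqref{eq:free}, $\psi=R_0u=Ku+\Gamma c$. Solving for $\psi$, and inserting the result in the definition of $c$, we get
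\begin{equation}\label{eq:system}
 \psi=G(K\phi+\Gamma c),\qquad(S-U_0\sC)c=iU_0\Gamma^\dagger(1-WK)\phi.
\end{equation}
For real $E$ and $\lambda$, \eqref{eq:free} gives $W-W^*=W^*(K^*-K)W=-iW^*\Gamma\Gamma^*W$. This is equivalent to the identity $\sC^*\sC=1$ after compression by $\Gamma$, and in particular implies it.

\emph{Step 2: a first order recursion.} Let $\beta=10\alpha$ and $B=U_0(\sC-1)$. By \eqref{eq:coeff}, $\sum_je^{9\beta|j|}\|B_j\|_\beta=O(\lambda)$, and the terms with $j\ne0$ contribute $O(\lambda^2)$. Take a ball of slice operators around $U_0$ in $\fA_\beta$, of fixed radius, on which $\|M^{\pm1}\|_\beta\le e^\alpha$. On this ball \eqref{eq:growth} holds, and $M\mapsto M^{[j]}$ is Lipschitz with constant $C|j|e^{3\beta|j|}$. For small $\lambda$, the contraction principle thus gives a solution of
\begin{equation}\label{eq:fixed}
 M=U_0+\sum_jB_jM^{[j]}.
\end{equation}
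It is analytic in $(E,\lambda)$, and $M=U_0(1-i\lambda a)+O(\lambda^2)$. With $N=S^{-1}M$, equation \eqref{eq:fixed} gives
\[
 S-U_0\sC=S-M+\sum_jB_jS^j(N^j-1).
\]
Now $N^j-1=-N_{(j)}(1-N)=-N_{(j)}S^{-1}(S-M)$, where $N_{(j)}$ is a sum of $|j|$ terms $\pm N^l$ with $|l|\le|j|$. Hence
\begin{equation}\label{eq:factor}
 S-U_0\sC=(1+Y)(S-M),\qquad Y=-\sum_jB_jS^jN_{(j)}S^{-1},\qquad\|Y\|_\beta=O(\lambda^2).
\end{equation}

\emph{Step 3: current conservation.} Let $E$ and $\lambda$ be real, and let $c_x=M_{x,0}c_0$. This sequence grows at most like $e^{\alpha|x|}$, and by \eqref{eq:fixed} it solves $c_{x+1}=U_0(\sC c)_x$. Its current through the cut at $n$ is the absolutely convergent sum
\[
 \mathcal I_n=\|c_n\|^2+\sum_{x,x'}(1_{x\ge n}-1_{x'\ge n})\,\big((\sC c)_x,\sC(x,x')c_{x'}\big).
\]
Since $U_0$ is unitary and $\sC^*\sC=1$,
\[
 \mathcal I_n-\mathcal I_{n+1}=\|c_n\|^2-\|c_{n+1}\|^2+\|(\sC c)_n\|^2-\big((\sC^*\sC c)_n,c_n\big)=0.
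\]
We have $\operatorname{Re}\mathcal I_n=(c_n,g(\sigma^n\omega)c_n)$, where $g=\frac12(g_1+g_1^\dagger)$ and
\[
 g_1=1+\sum_{j}\sum_x(1_{x\ge0}-1_{x+j\ge0})\,(M^{[x+1]})^\dagger\,U_0\,(\Theta^x\sC_j)\,M^{[x+j]}.
\]
For each $j$ there are $|j|$ nonzero terms, and in them $|x|,|x+1|,|x+j|\le|j|$. Each has norm at most $Ce^{8\beta|j|}\|\sC_j\|_\beta$. By \eqref{eq:coeff}, $g$ is analytic in $(E,\lambda)$ with values in $\fA_\beta$, and $g=1+O(\lambda^2)$. Conservation of $\mathcal I_n$ says that $M^*(\Theta g)M=g$ for real parameters. Define $g^{\pm1/2}$ by power series and set
\[
 U=(\Theta g)^{1/2}Mg^{-1/2}.
\]
For real parameters $U$ is an invertible isometry, hence unitary. Property (a) holds for small $\lambda$.

\emph{Step 4: conclusion.} For $E\in I$, the operator $-iU^*\partial_EU$ is self-adjoint and equals ${\rm diag}(\partial_E\kappa_n)+O(\lambda)$. This gives $c_1$ and $c_2$. The expansion
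\[
 U(E\pm i\eta)=U(E)\big(1\mp\eta(-iU^*\partial_EU)+O(\eta^2)\big)
\]
then gives \eqref{eq:contract}. In particular $S-U$ is invertible at $E\pm i\eta$. Since $S-M=(\Theta g)^{-1/2}(S-U)g^{1/2}$, equations \eqref{eq:system} and \eqref{eq:factor} yield \eqref{eq:resolvent} with
\[
 F=GK,\qquad\Fout=G\Gamma g^{-1/2},\qquad\Fin=i(\Theta g)^{1/2}(1+Y)^{-1}U_0\Gamma^\dagger(1-WK).
\]
In case (d), the blocks $W(x,x')$ vanish unless both $x$ and $x'$ lie in $[0,L)$. So $M(\sigma^x\omega)=U_0$ for $x\notin[0,L)$, and $g(\sigma^n\omega)=1$ for $n\le0$ and for $n\ge L$. If $\omega=0$, then $G=1$, $W=0$, $Y=0$ and $g=1$.
\end{proof}

By \eqref{eq:contract}, the blocks of $(S-U)^{-1}$ are given by convergent Neumann series:
\begin{equation}\label{eq:blocks}
 (S-U)^{-1}(x,l)=\begin{cases}\ \ \,1_{l<x}\,U_{x,l+1}&\text{at }E+i\eta,\\ -1_{l\ge x}\,U_{x,l+1}&\text{at }E-i\eta.\end{cases}
\end{equation}

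\begin{corollary}\label{cor:lap}
The blocks $R(E\pm i\eta)(x,x')$ converge as $\eta\downarrow0$, uniformly for $E\in I$. In particular, $H$ has no singular spectrum in $I$.

Let $\phi$ be supported in finitely many cells. There are slice operators $\Psi$ and $\Phi$, bounded and analytic on $\mO$ with values in $\fA_\alpha$, such that for $f\in C_c^\infty(\mathring I)$ and $\psi(t)=e^{-itH}f(H)\phi$,
\begin{equation}\label{eq:rep}
 \psi_x(t)=\frac1{2\pi}\int e^{-iEt}f(E)\,\varphi_x(E)\,dE,\qquad\varphi_x=(\Theta^x\Psi)\,U^{[x]}\,\Phi\,\delta_0 .
\end{equation}
Here $\delta_0\in\ell^2(\Zm)$, and the slice operators are evaluated at $\omega$.
\end{corollary}

\begin{proof}
Insert \eqref{eq:blocks} in \eqref{eq:resolvent}. The blocks of $\Fin$ and $\Fout$ decay like $e^{-10\alpha|x-x'|}$, while $\|U_{x,l}\|\le e^{\alpha|x-l|}$. Both sums therefore define analytic functions on $\mO$, which proves the first claims. Their difference is
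\[
 \sum_{x_1,l}\Fout(x,x_1)\,U_{x_1,l+1}\,\Fin(l,x'),\qquad U_{x_1,l+1}=U_{x_1,x}\,U_{x,0}\,U_{0,l+1}.
\]
Let $\phi^{x'}$ be the convolution operator in $z$ with $\phi^{x'}\delta_0=\phi_{x'}$. Stone's formula gives \eqref{eq:rep} with
\[
 \Psi=\sum_j\Fout_j\,U^{[j]},\qquad\Phi=-i\sum_{l,x'}(U^{[l+1]})^{-1}\,(\Theta^l\Fin_{x'-l})\,\phi^{x'}.
\]
Both series converge in $\fA_\alpha$, by \eqref{eq:coeff} and \eqref{eq:growth} with $\beta=\alpha$.
\end{proof}

\section{Spectral analysis of the averaged dynamics}\label{sec:gap}

We now use the law of $\omega$. For slice operators on $\ell^2(\Zm;\Cm^\nu)$, let
\[
 \mT(A)=\frac1\nu\,\E\trr A(0,0),\qquad\|A\|_2^2=\mT(A^*A),
\]
where $A(z,z')$ are the blocks in $z$. By covariance, $\mT$ is a trace. Left and right multiplication by a slice operator $A$ are therefore bounded for $\|\cdot\|_2$ by $\sup_\omega\|A\|$. Products of two amplitudes \eqref{eq:rep} are governed by
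\begin{equation}\label{eq:L}
 \mL A=U^\dagger(E')\,(\Theta A)\,U^{(k)}(E),\qquad\mL^xA=U^{[x]}(E')^\dagger\,(\Theta^xA)\,U^{[x]}(E)^{(k)}\quad(x\ge0).
\end{equation}
For real $(E',E,k)$ this map is unitary for $\|\cdot\|_2$. We change the norm so that it has a spectral gap.

\subsection{A weighted space}

Let $\E_x$ be the average over the slice $\omega_x$. These are commuting orthogonal projections on the completion for $\|\cdot\|_2$. That completion is the orthogonal sum, over the finite sets $\Sigma\subset\Zm$, of the ranges $\mX_\Sigma$ of $\prod_{x\in\Sigma}(1-\E_x)\prod_{x\notin\Sigma}\E_x$. This is the Hoeffding decomposition. The space $\mX_\emptyset$ consists of the deterministic Fourier multipliers, so $\mX_\emptyset=L^2(\Tm;\Cm^{\nu\times\nu})$.

Put $\theta=e^{-\alpha/2}$. Let $\mX$ be the completion of the finite sums $A=\sum A_\Sigma$, $A_\Sigma\in\mX_\Sigma$, for the norm
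\[
 \|A\|_\mX^2=\sum_\Sigma w(\Sigma)^2\|A_\Sigma\|_2^2,\qquad w(\Sigma)=\theta^{\,\min(\Sigma\cup\{0\})+\max(\Sigma\cup\{0\})}.
\]
Dependence on slices far to the left is penalized, and dependence on slices far to the right is discounted. Since $w(\emptyset)=1$, the trace $\mT$ is bounded on $\mX$.

\begin{lemma}\label{lem:space}
(i) $\Theta$ is the identity on $\mX_\emptyset$ and has norm at most $\theta$ on $\mX_\emptyset^\perp$.

\noindent(ii) If $A$ has radius $m$, then left and right multiplication by $A$ have norm at most $e^{\alpha m}\sup_\omega\|A\|$ on $\mX$.
\end{lemma}

\begin{proof}
(i) $\Theta$ maps $\mX_\Sigma$ onto $\mX_{\Sigma+1}$ and preserves $\|\cdot\|_2$. Let $\Sigma\neq\emptyset$. Neither term in the exponent of $w$ decreases under $\Sigma\to\Sigma+1$. The first increases by one if $\min\Sigma<0$, and the second if $\max\Sigma\ge0$. One of these two cases always occurs.

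(ii) Multiplication by $A$ commutes with $\E_x$ for $|x|>m$. It thus preserves the sum of all the $\mX_\Sigma$ with a given $\Sigma\setminus[-m,m]$. On such a sum, each of the two terms in the exponent varies by at most $m$. Hence $w$ varies by a factor at most $\theta^{-2m}=e^{\alpha m}$.
\end{proof}

Consequently, every slice operator $A=\sum A_m$, with $A_m$ of radius $m$ and $\sum e^{\alpha m}\sup_\omega\|A_m\|<\infty$, is a bounded multiplier of $\mX$. It defines the element $A\cdot1$ of $\mX$, and on such elements the products, $\Theta$ and $\mT$ have their usual meaning. This applies to $A^{(k)}$ whenever $A\in\fA_\alpha$ and $|\operatorname{Im}k|<\gamma$, with analytic dependence on $k$. In particular, $\mL$ is bounded on $\mX$ and analytic in $(E',E,k,\lambda)$.

\subsection{The spectral gap}

\begin{lemma}\label{lem:coercive}
There is $c>0$ such that $\|[a,b]\|_2^2\ge c\|b\|_2^2$ for all $E\in I$ and all $b\in\mX_\emptyset$ with $\mT(b)=0$. For diagonal $b$ we have $\|[a,b]\|_2^2=2\langle\bar b\,\mB b\rangle$.
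\end{lemma}

\begin{proof}
The $Q_{0,z}$ are independent and centered, so
\begin{equation}\label{eq:form}
 \|[a,b]\|_2^2=\frac1\nu\iint\E\,\big\|\hat a(p,p')b(p')-b(p)\hat a(p,p')\big\|_{\rm HS}^2\,\frac{dp\,dp'}{4\pi^2}.
\end{equation}
This gives the second claim. The form \eqref{eq:form} is represented by the operator
\[
 b\mapsto\Upsilon b+b\Upsilon-2\,\E[aba],\qquad\Upsilon(p)=\int\E\big[\hat a(p,p')\hat a(p,p')^*\big]\frac{dp'}{2\pi}.
\]
The kernel of $\E\,\hat a(p,p)^2$ is almost surely invariant under $\hat a(p,p)$, so it is trivial by [H3]. By continuity in $p'$, the matrix $\Upsilon(p)$ is positive definite. The map $b\mapsto\E[aba]$ is an integral operator with continuous kernel. Hence $0$ is not in the essential spectrum, and every null vector $b$ is continuous.

For such $b$ the integrand in \eqref{eq:form} vanishes everywhere. At $p=p'$, this says that the eigenspaces of $b(p)$ are almost surely invariant under $\hat a(p,p)$. So $b(p)$ is a scalar. Since $\E\|\hat a(p,p')\|^2>0$ near the diagonal, $b$ is locally constant, hence constant. This gives $c>0$ at each $E$. Norm continuity in $E$ makes it uniform on $I$.
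\end{proof}

Write $\mL_E$ for $\mL$ at $E'=E\in I$ and $k=0$. Because $U$ is unitary, $\mL_E1=1$ and $\mT\circ\mL_E=\mT$. So $\mX=\Cm1\oplus\mX'$, with $\mX'=\ker\mT$, and both summands are invariant.

\begin{lemma}\label{lem:gap}
For small $\lambda>0$ and all $E\in I$, the spectral radius of $\mL_E$ on $\mX'$ is at most $1-c\lambda^2$.

Let $\sP_{\rm d}$ be the orthogonal projection of $\mX'$ onto the diagonal multipliers of mean zero. Then, in operator norm on $\mX'$,
\begin{equation}\label{eq:inverse}
 (1-\mL_E)^{-1}=\lambda^{-2}\,\mB^{-1}\sP_{\rm d}+O(\lambda^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
We work in $\mX'$. By Proposition \ref{prop:reduction}(a),
\[
 \mL_E=\mL_0+\lambda\mL_1+O(\lambda^2),\qquad\mL_0A=U_0^*(\Theta A)U_0,\qquad\mL_1A=i[a,\mL_0A].
\]
Let $\sP$ be the orthogonal projection onto $\mX'\cap\mX_\emptyset$. It commutes with $\mL_0$, and $\|\mL_0\sP^\perp\|\le\theta$ by Lemma \ref{lem:space}. For $|\zeta|\ge(1+\theta)/2$ and small $\lambda$, the block $\zeta-\sP^\perp\mL_E\sP^\perp$ is thus invertible, with inverse $(\zeta-\mL_0)^{-1}+O(\lambda)$. So $\zeta-\mL_E$ is invertible whenever $\zeta-\mathcal F(\zeta)$ is, where
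\[
 \mathcal F(\zeta)=\sP\mL_E\sP+\sP\mL_E\sP^\perp(\zeta-\sP^\perp\mL_E\sP^\perp)^{-1}\sP^\perp\mL_E\sP .
\]

We claim that the second term is $O(\lambda^3)$. Its coefficient of order $\lambda^2$ is $\sP\mL_1(\zeta-\mL_0)^{-1}\mL_1\sP$. Since $a\in\mX_{\{0\}}$, the range of $\mL_1\sP$ lies in $\mX_{\{0\}}$. The operator $(\zeta-\mL_0)^{-1}$ maps this space into the sum of the $\mX_{\{n\}}$ with $n\ge0$. Finally $\mL_1$ maps $\mX_{\{n\}}$ into $\mX_{\{0,n+1\}}$, which $\sP$ annihilates. This proves the claim.

The first term is $b\mapsto\E[U^*bU]$. Using $\|U^*bU\|_2=\|b\|_2$ and Lemma \ref{lem:coercive},
\begin{align*}
 \|\E[U^*bU]\|_2^2&=\|b\|_2^2-\big\|U^*bU-\E[U^*bU]\big\|_2^2\\
 &=\|b\|_2^2-\lambda^2\|[a,U_0^*bU_0]\|_2^2+O(\lambda^3)\|b\|_2^2\ \le\ (1-c'\lambda^2)\|b\|_2^2 .
\end{align*}
Hence $\|\mathcal F(\zeta)\|\le1-c\lambda^2$ for small $\lambda$. This proves the bound on the spectral radius.

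For \eqref{eq:inverse} we take the Schur complement at $\zeta=1$ with respect to $\sP_{\rm d}$. The operator $1-\mL_0$ vanishes on the range of $\sP_{\rm d}$. It is boundedly invertible on the orthogonal complement, because the $e^{i\kappa_n}$ are distinct. The off-diagonal blocks of $1-\mL_E$ are $O(\lambda)$. By the argument above, the Schur complement equals $\sP_{\rm d}(1-\mL_E)\sP_{\rm d}+O(\lambda^3)$.

Write $U=U_0(1-i\lambda a+\lambda^2u_2+O(\lambda^3))$. Unitarity gives $u_2+u_2^*=-a^2$. A diagonal multiplier $b$ commutes with $U_0$, so
\[
 \E[U^*bU]=b+\lambda^2\,\E[aba+u_2^*b+bu_2]+O(\lambda^3)\|b\|_2 .
\]
The $n$th diagonal entry of $\E[u_2^*b+bu_2]$ is $-\E[a^2]_{nn}b_n$. Comparing with \eqref{eq:B}, the Schur complement is $\lambda^2\mB+O(\lambda^3)$. By Lemma \ref{lem:coercive} its inverse is $\lambda^{-2}\mB^{-1}+O(\lambda^{-1})$. The block inversion formula gives \eqref{eq:inverse}.
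\end{proof}

\subsection{The leading eigenvalue}

\begin{proposition}\label{prop:eigenvalue}
There is $\lambda_0>0$ such that the following holds for $0<\lambda<\lambda_0$ and $E_0\in I$. On a complex neighborhood of $(E_0,E_0,0)$, which depends on $\lambda$, there are an analytic function $\Lambda(E',E,k)$ and an analytic family of rank-one projections $\Pi$ such that, uniformly,
\begin{equation}\label{eq:power}
 \mL^x=e^{x\Lambda}\,\Pi+O(\vartheta^x),\qquad x\ge0,
\end{equation}
for some $\vartheta<1$. For real arguments $\operatorname{Re}\Lambda\le0$. For $E\in I$,
\begin{equation}\label{eq:Lambda}
 \Lambda(E+\eps,E,k)=-i\tau(E)\,\eps-\tfrac12d(E)\,k^2+O(\eps^2+|\eps k|+|k|^3).
\end{equation}
The functions $\tau$ and $d$ are continuous and positive, $2c_1\le\tau\le c_2/2$, and
\begin{equation}\label{eq:taud}
 \tau=\langle\partial_E\kappa\rangle+O(\lambda),\qquad d=2\lambda^{-2}\big\langle\partial_p\kappa\;\mB^{-1}\partial_p\kappa\big\rangle+O(\lambda^{-1}).
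\end{equation}
\end{proposition}

\begin{proof}
Lemma \ref{lem:gap} and analytic perturbation theory \cite{Kato} give \eqref{eq:power}. At $(E,E,0)$ we have $\Lambda=0$ and $\Pi A=\mT(A)1$. For real arguments $\mL^x1$ is unitary, so $|\mT(\mL^x1)|\le1$. Since $\mT(\Pi1)$ is close to $1$, this forces $\operatorname{Re}\Lambda\le0$.

First order perturbation theory gives $\partial_{E'}\Lambda=\mT((\partial_EU)^*U)=-i\tau$, where $\tau=\mT(-iU^*\partial_EU)$. The claims about $\tau$ follow from Proposition \ref{prop:reduction}.

Let $\nabla=i[Z,\cdot\,]$, so that $\mT\circ\nabla=0$. The displacement in one step is the self-adjoint operator
\[
 J=-iU^*\nabla U=U^*ZU-Z=-{\rm diag}(\partial_p\kappa_n)+O(\lambda).
\]
At $(E,E,0)$ we have $(\partial_k\mL)A=i(\mL_EA)J$, hence $\partial_k\Lambda=i\mT(J)$. This is a noncommutative winding number \cite{PS}, and it does not depend on $\lambda$. Indeed, by cyclicity,
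\[
 \partial_\lambda\mT(U^{-1}\nabla U)=\mT\big(\nabla(U^{-1}\partial_\lambda U)\big)=0 .
\]
At $\lambda=0$ it vanishes, because the $\kappa_n$ are periodic in $p$. Thus $\partial_k\Lambda=0$ and $J\in\mX'$.

Next, $\mT((\partial_k^2\mL)1)=\mT(U^*\nabla^2U)=-\mT(J^2)$. Second order perturbation theory gives
\[
 d:=-\partial_k^2\Lambda=\mT(J^2)+2\sum_{n\ge1}\mT\big((\mL_E^nJ)\,J\big)=2\,\mT\big(((1-\mL_E)^{-1}J)\,J\big)-\mT(J^2).
\]
Each term of the series is the trace of a product of two self-adjoint operators, so $d$ is real. Inserting \eqref{eq:inverse} proves \eqref{eq:taud}. By [H1](ii) and compactness, $\langle\partial_p\kappa\;\mB^{-1}\partial_p\kappa\rangle$ is bounded below on $I$ by a positive constant. So $d>0$ on $I$ for small $\lambda$.
\end{proof}

We define $v=1/\tau$ and $D=d/\tau$. Then \eqref{eq:taud} is Theorem \ref{thm:main}(iii).

\section{Long-time and long-distance asymptotics}\label{sec:asym}

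From now on $\lambda\in(0,\lambda_0)$ is fixed, and constants may depend on it. We first confine the wave packet to a range of positive velocities. The interval $\mathcal V=[1/(2c_2),\,2/c_1]$ contains every $v(E)$.

\begin{lemma}\label{lem:cone}
Let $\phi$ be supported in finitely many cells and $f\in C_c^\infty(\mathring I)$. For all $m,n\ge0$ there is $C$ such that, for all $\omega$,
\[
 \|Z^m\psi_x(t)\|\le C\,(t+|x|)^{-n}\qquad\text{when }t\ge1\text{ and }x/t\notin\mathcal V .
\]
\end{lemma}

\begin{proof}
By Cauchy's estimate, $\|(U^{\pm1})^{(k)}-U^{\pm1}\|\le C|k|$ for $|k|\le\gamma/2$. For complex $k$ with $|k|\le\gamma/(2+2|x|)$, the vector $e^{ikZ}\varphi_x$ thus has norm at most $C\sup_\omega\|U^{\pm1}\|^{|x|}$, the sign being that of $x$. A second use of Cauchy's estimate gives, on $\mO$,
\[
 \|Z^m\varphi_x\|\le C(1+|x|)^m\sup_\omega\|U^{\pm1}\|^{|x|}.
\]
Let $\tilde f$ be a smooth extension of $f$, supported in $\mathring I+i(-\eta_0,\eta_0)$, with $\bar\partial\tilde f(E+i\eta)=O(|\eta|^{n'})$ for every $n'$. By Stokes' formula, \eqref{eq:rep} is a constant times the integral of $\bar\partial\tilde f(\zeta)\,e^{-i\zeta t}\varphi_x(\zeta)$ over either half-plane.

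If $x<t/(2c_2)$ we use the lower half-plane, and if $x>2t/c_1$ the upper one. In both cases \eqref{eq:contract} gives
\[
 \|e^{-i\zeta t}Z^m\varphi_x(\zeta)\|\le C(1+|x|)^me^{-c|\operatorname{Im}\zeta|(t+|x|)}.
\]
Integrating against $|\operatorname{Im}\zeta|^{n'}$ with $n'$ large proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: narrow energy windows.} Let $\phi$ be supported in finitely many cells, and let $f\in C_c^\infty(\mathring I)$ be supported near a point $E_0$. We take the support so small that Proposition \ref{prop:eigenvalue} applies to all $E,E'$ in it, and that \eqref{eq:Lambda} gives
\begin{equation}\label{eq:away}
 |1-e^{\Lambda(E',E,k)}|\ge c|E'-E|-Ck^2
\end{equation}
for small real $k$. By \eqref{eq:rep}, \eqref{eq:L}, cyclicity and \eqref{eq:power}, we have for $x\ge0$
\begin{align*}
 \E\big(\varphi_x(E'),e^{ikZ}\varphi_x(E)\big)&=\nu\,\mT\Big(\mL^x\big(\Psi^\dagger(E')\Psi^{(k)}(E)\big)\;\Phi^{(k)}(E)\Phi^\dagger(E')\Big)\\
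 &=\mathsf m(E',E,k)\,e^{x\Lambda(E',E,k)}+O(\vartheta^x),
\end{align*}
with $\mathsf m$ analytic. The remainder is analytic in $k$, so its $k$-derivatives are also $O(\vartheta^x)$.

For $\chi\in C_c^\infty(0,\infty)$ and $k\in\Rm$, let
\[
 \mathcal M_t(k)=\sum_x\chi(x/t)\,\E\big(\psi_x(t),e^{ikZ/\sqrt t}\psi_x(t)\big).
\]
Substituting $E'=E+s/t$, and evaluating $\mathsf m$ and $\Lambda$ at $(E',E,k/\sqrt t)$, we obtain
\begin{equation}\label{eq:Mt}
 \mathcal M_t(k)=\frac1{4\pi^2}\iint e^{is}\,\overline{f(E')}f(E)\;\mathsf m\;\Big[\frac1t\sum_x\chi(x/t)e^{x\Lambda}\Big]\,ds\,dE+O(e^{-ct}).
\end{equation}
Since $\operatorname{Re}\Lambda\le0$, the bracket is bounded. Summing by parts $n$ times also bounds it by $C_n(t|1-e^\Lambda|)^{-n}$. With \eqref{eq:away}, this gives
\begin{equation}\label{eq:dominate}
 \Big|\frac1t\sum_x\chi(x/t)e^{x\Lambda}\Big|\le C_n(1+|s|)^{-n}\qquad\text{for every }n,
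\end{equation}
uniformly in $E$ and in large $t$.

For fixed $s$, \eqref{eq:Lambda} gives $t\Lambda\to-i\tau s-\frac12dk^2$. The bracket is a Riemann sum and tends to $\int\chi(r)e^{-r(i\tau s+dk^2/2)}dr$. Dominated convergence and Fourier inversion in $s$ now give
\begin{equation}\label{eq:limit}
 \lim_{t\to\infty}\mathcal M_t(k)=\int\chi(v(E))\,e^{-\frac12D(E)k^2}|f(E)|^2\varrho(E)\,dE,\qquad\varrho(E)=\frac{\mathsf m(E,E,0)}{2\pi\tau(E)} .
\end{equation}

Take $k=0$ and $\chi=1$ on $\mathcal V$. By Lemma \ref{lem:cone}, the limit is $\E\|f(H)\phi\|^2$. Since $f$ is arbitrary, $d\mu_\phi=\varrho\,dE$ near $E_0$. Now take $\chi(r)=e^{i\xi r}$ on $\mathcal V$. Then \eqref{eq:limit} and Lemma \ref{lem:cone} give \eqref{eq:clt} for our $f$ and $\phi$.

\emph{Step 2: moments.} Differentiate \eqref{eq:Mt} $2m$ times in $k$, at $k=0$. Because $\partial_k\Lambda(E,E,0)=0$, we have $t^{1/2}\partial_k\Lambda(E',E,0)=O(|s|)$. For $l\ge2$ we have $t^{1-l/2}\partial_k^l\Lambda=O(1)$. The derivatives thus multiply $e^{x\Lambda}$ by a polynomial in $x/t$ whose coefficients are $O((1+|s|)^{2m})$. The powers of $x/t$ can be absorbed in $\chi$, so \eqref{eq:dominate} shows that $\partial_k^{2m}\mathcal M_t(0)$ stays bounded. Choosing $\chi\ge0$ equal to $1$ on $\mathcal V$ and using Lemma \ref{lem:cone}, we conclude that
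\begin{equation}\label{eq:moments}
 \E\|Z^m\psi(t)\|^2\le C_mt^m,\qquad\E\|X^m\psi(t)\|^2\le C_mt^{2m},\qquad t\ge1 .
\end{equation}

\emph{Step 3: general data.} Let $f\in C_c^\infty(\mathring I)$ be arbitrary. Choose finitely many real functions $g_l\in C_c^\infty(\mathring I)$, with supports as small as Step 1 requires, such that $\sum g_l^2=1$ on the support of $f$. Writing $f=\sum g_l^2f$ and using the triangle inequality, we obtain \eqref{eq:moments} for $f$.

Let $O_t=e^{i\xi X/t+ikZ/\sqrt t}$. Conjugation by $O_t$ translates the fibers of $H_0$ by an amount that tends to $0$, so $\|[O_t,R_0(\pm i)]\|\to0$ by [H1](o). Since $O_t$ commutes with $Q$, the same is true of $R(\pm i)$, uniformly in $\omega$. By the Stone--Weierstrass theorem it is also true of $g_l(H)$. Hence
\[
 (\psi(t),O_t\psi(t))=\sum_l\big(g_l(H)\psi(t),\,O_t\,g_l(H)\psi(t)\big)+o(1).
\]
Applying Step 1 to each $g_lf$ gives \eqref{eq:clt} for $f$. By L\'evy's continuity theorem the laws converge weakly. The bounds \eqref{eq:moments}, valid for all $m$, then imply that all moments converge. This is (ii).

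Finally, both sides of \eqref{eq:clt} are bounded by $\int|f|^2d\mu_\phi$, uniformly in $t$, and come from sesquilinear forms in $f(H)\phi$. The measure $\mu_\phi$ has no atoms in $I$ by Corollary \ref{cor:lap}. So (i) follows for all $\phi$ and all bounded Borel $f$ by approximation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slab}]
Let $\omega^L$ be $\omega$ with the slices outside $[0,L)$ set to $0$. We apply \eqref{eq:resolvent} and \eqref{eq:blocks} at $\omega^L$. As $x\to+\infty$ and $x'\to-\infty$, the block $F(x,x')$ tends to $0$. By the definition of $\fA_{10\alpha}$, row $x$ of $\Fout$ and column $x'$ of $\Fin$ converge in $\ell^1$ norm to their values at $\omega=0$. Since $U$ is unitary, Proposition \ref{prop:reduction}(d) gives
\[
 R_L(E+i0)(x,x')=\Gamma\,U_{x,x'+1}\,iU_0\Gamma^*+o(1),\qquad U_{x,x'+1}=U_0^{x-L}\,U^{[L]}(\omega^L)\,U_0^{-x'-1}.
\]
Thus \eqref{eq:FL} holds with the unitary operator $T_L=U^{[L]}(\omega^L)$. As the $e^{i\kappa_n}$ are distinct, Vandermonde's determinant shows that $\sum_{l=0}^{\nu-1}\|\Gamma U_0^lb\|^2\ge c\|b\|^2$. Using this on both sides of $T_L$ proves uniqueness.

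The characteristic function in the theorem is $\mT(T_L^*T_L^{(k')})$, with $k'=k/\sqrt L$. Let $\ell=\lfloor L^{1/4}\rfloor$. For $\ell\le x<L-\ell$ we have $\|U(\sigma^x\omega^L)-U(\sigma^x\omega)\|\le Ce^{-\alpha\ell}$. Therefore
\[
 T_L=A\,(\Theta^\ell U^{[L-2\ell]})\,A'+O(Le^{-\alpha\ell}),
\]
where $A$ and $A'$ are unitary slice operators, each a product of $\ell$ steps. Conjugation by $e^{ik'Z}$ changes them by $O(\ell|k'|)=o(1)$. By cyclicity and stationarity,
\[
 \mT(T_L^*T_L^{(k')})=\mT(\mL^{L-2\ell}1)+o(1),
\]
with $\mL$ evaluated at $(E,E,k')$. By \eqref{eq:power} and \eqref{eq:Lambda}, this tends to $e^{-d(E)k^2/2}$.
\end{proof}

\section{Application to Dirac and lattice operators}\label{sec:Dirac}

We prove Theorem \ref{thm:examples}. In both cases [H2] is clear.

\subsection{Dirac operators with domain walls}

Here $\fh=L^2([0,1)\times\Rm;\Cm^2)$. Let $h_{\rm per}$ be the operator \eqref{eq:Dirac} on the cell, with periodic boundary conditions in $s$. The fibers of \eqref{eq:stack} are
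\[
 \hat H_0(\xi,p)=e^{i\xi s}\,(h_{\rm per}-\xi\sigma_1)\,e^{-i\xi s}+2t_\perp\cos p .
\]
Since $s$ and $\sigma_1$ are bounded on $\fh$, the resolvent is analytic. This is [H1](o).

The spectrum of $\hat H_0(\xi,p)$ is discrete. It is obtained by adding $2t_\perp\cos p$ to the eigenvalues of $h$ at the wave numbers $\xi+2\pi\Zm$. For $|E|<\sqrt{\rho_1}-2t_\perp$, only the linear branch contributes. Hence $\nu=1$ and
\[
 \kappa(E,p)=E-2t_\perp\cos p,\qquad\Gamma(E,p)=e^{i\kappa s}\phi_0(y).
\]
This gives [H1](i) and (ii). Set $\hat u(\zeta)=\iint e^{i\zeta s}\phi_0^*u\phi_0\,ds\,dy$. Then
\[
 \hat a(p,p')=\varpi\,\hat u\big(2t_\perp(\cos p-\cos p')\big),
\]
and [H3] holds because $\hat u(0)\neq0$.

The constants can be made explicit. The kernel $\E|\hat a(p,p')|^2$ is even in $p'$. On odd functions, $\mB$ is therefore multiplication by the rate $\Upsilon(p)=\int\E|\hat a(p,p')|^2dp'/2\pi$. Since $\partial_p\kappa=2t_\perp\sin p$, formula \eqref{eq:vD} becomes
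\[
 v=1+O(\lambda),\qquad D=\frac{8t_\perp^2}{\lambda^2}\int_\Tm\frac{\sin^2p}{\Upsilon(p)}\,\frac{dp}{2\pi}+O(\lambda^{-1}).
\]

\subsection{Lattice Chern insulators with Anderson disorder}

Here $\fh=\ell^2(\Nm;\Cm^N)$, and $\hat H_0(\xi,p)=\hat h(\xi)+2t_\perp\cos p$ is a trigonometric polynomial. This gives [H1](o).

By assumption, the edge branch of $h$ has an analytic increasing inverse $\xi_0:(E_1,E_2)\to\Rm$. Therefore $\nu=1$ and $\kappa(E,p)=\xi_0(E-2t_\perp\cos p)$, which gives [H1](i) and (ii).

Finally, $q$ is multiplication by independent copies $\varpi_y$ of $\varpi$. Hence $\hat a(p,p)=\sum_y\varpi_y|\Gamma(y)|^2$, and its variance is $\E\varpi^2\sum_y|\Gamma(y)|^4>0$. This is [H3], and the proof of Theorem \ref{thm:examples} is complete. \qed

\begin{thebibliography}{99}
\small

\bibitem{Bal} G. Bal, Topological protection of perturbed edge states, \emph{Commun. Math. Sci.} 17 (2019); arXiv:1709.00605.

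\bibitem{BF} L. Balents and M. P. A. Fisher, Chiral surface states in the bulk quantum Hall effect, \emph{Phys. Rev. Lett.} 76 (1996), 2782.

\bibitem{BY} S. Becker and M. Yang, Don't mind the gap: absolutely continuous edge spectrum in a mobility gap, arXiv:2609.25000.

\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, preprint (2025).

\bibitem{BKL} M. Blank, G. Keller and C. Liverani, Ruelle--Perron--Frobenius spectrum for Anosov maps, \emph{Nonlinearity} 15 (2002), 1905--1973.

\bibitem{BW} A. Bols and A. H. Werner, Absolutely continuous edge spectrum of Hall insulators on the lattice, arXiv:2101.08603.

\bibitem{CD} J. T. Chalker and A. Dohmen, Three-dimensional disordered conductors in a strong magnetic field: surface states and quantum Hall plateaus, \emph{Phys. Rev. Lett.} 75 (1995), 4496.

\bibitem{CB} B. Chen and G. Bal, Scattering theory of topologically protected edge transport, arXiv:2307.13540.

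\bibitem{DRF} W. De Roeck and J. Fr\"ohlich, Diffusion of a massive quantum particle coupled to a quasi-free thermal medium, \emph{Comm. Math. Phys.} 303 (2011), 613--707.

\bibitem{Dr} R. D. Driver, Linear differential systems with small delays, \emph{J. Differential Equations} 21 (1976).

\bibitem{DSZ} A. Drouot, J. Shapiro and X. Zhu, Absolutely continuous spectrum for truncated topological insulators, arXiv:2410.02157.

\bibitem{Druist} D. P. Druist, P. J. Turley, K. D. Maranowski, E. G. Gwinn and A. C. Gossard, Observation of chiral surface states in the integer quantum Hall effect, \emph{Phys. Rev. Lett.} 80 (1998), 365.

\bibitem{DYYY} S. Dubova, K. Yang, H.-T. Yau and J. Yin, Delocalization of two-dimensional random band matrices, preprint (2025).

\bibitem{ESY1} L. Erd\H os, M. Salmhofer and H.-T. Yau, Quantum diffusion for the Anderson model in the scaling limit, \emph{Ann. Henri Poincar\'e} 8 (2007), 621--685.

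\bibitem{ESY2} L. Erd\H os, M. Salmhofer and H.-T. Yau, Quantum diffusion of the random Schr\"odinger evolution in the scaling limit, \emph{Acta Math.} 200 (2008), 211--277.

\bibitem{EY} L. Erd\H os and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, \emph{Comm. Pure Appl. Math.} 53 (2000), 667--735.

\bibitem{FL} D. S. Fisher and P. A. Lee, Relation between conductivity and transmission matrix, \emph{Phys. Rev. B} 23 (1981), 6851.

\bibitem{FGW} J. Fr\"ohlich, G. M. Graf and J. Walcher, On the extended nature of edge states of quantum Hall Hamiltonians, \emph{Ann. Henri Poincar\'e} 1 (2000), 405--442.

\bibitem{HH} H. Hennion and L. Herv\'e, \emph{Limit Theorems for Markov Chains and Stochastic Properties of Dynamical Systems by Quasi-Compactness}, Lecture Notes in Math. 1766, Springer, 2001.

\bibitem{KS} Y. Kang and J. Schenker, Diffusion of wave packets in a Markov random potential, \emph{J. Stat. Phys.} 134 (2009), 1005--1022.

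\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976, Chapter VII.

\bibitem{OA3} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.

\bibitem{OA2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.

\bibitem{Pi} C.-A. Pillet, Some results on the quantum dynamics of a particle in a Markovian potential, \emph{Comm. Math. Phys.} 102 (1985), 237--254.

\bibitem{PS} E. Prodan and H. Schulz-Baldes, \emph{Bulk and Boundary Invariants for Complex Topological Insulators}, Springer, 2016.

\bibitem{SKR} H. Schulz-Baldes, J. Kellendonk and T. Richter, Simultaneous quantization of edge and bulk Hall conductivity, \emph{J. Phys. A} 33 (2000), L27--L32.

\end{thebibliography}

\end{document}
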